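\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\la}{\lambda}
\newcommand{\pl}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Tensor tomography with curvature of both signs]{Tensor tomography on closed manifolds with curvature of both signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study whether a smooth solution of a transport equation on the unit tangent bundle of a closed manifold is polynomial in the velocity when its source is. On surfaces, we prove this for every Anosov flow generated by a magnetic field and a Gaussian thermostat, twisted by an arbitrary connection and Higgs field. The conclusion fails for forces or attenuations of higher degree. For untwisted geodesic and magnetic flows in genus at least two, we show that the absence of conjugate points suffices. Each result extends Guillarmou's injectivity theorem for Anosov surfaces. In any dimension, we prove solenoidal injectivity of the X-ray transform on tensors of all orders when the weighted sectional curvature is negative. This covers Anosov metrics with focal points and with round balls of any radius less than $\pi/2$.
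\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 2$, and let $X$ be the geodesic vector field on its unit tangent bundle $SM$. A function on $SM$ has \emph{degree at most $m$} if its restriction to each fiber is a polynomial of degree at most $m$. A symmetric $m$-cotensor $f$ gives such a function, $\pi_m^*f(x,v)=f_x(v,\dots,v)$, and the X-ray transform $I_mf$ is the list of integrals of $\pi_m^*f$ over closed geodesics. Let $D$ be the symmetrized covariant derivative, so that $X\pi_{m-1}^*=\pi_m^*D$.

For Anosov geodesic flows it is conjectured that $\ker I_m\cap\ker D^*=0$ for all $m$ and $n$ (see \cite{DS,GL}). By the smooth Livsic theorem \cite{DMM}, this follows from the implication
\begin{equation}\label{deg}
u\in C^\infty(SM),\quad \deg Xu\leq m\quad\Longrightarrow\quad \deg u\leq\max(m-1,0).
\end{equation}
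Guillarmou \cite[Theorem 1.4]{Gu} proved the conjecture for surfaces, after Dairbekov--Sharafutdinov \cite{DS} for $m\leq1$ and Paternain--Salo--Uhlmann \cite{PSU1} for $m=2$. We extend his theorem in three directions.

Let first $M$ be an oriented surface. Let $V$ generate the rotations of the fibers, and write $u=\sum_{k\in\zz}u_k$ with $Vu_k=iku_k$. For a real function $\la\in C^\infty(SM)$ of degree at most $1$, set $F=X+\la V$. The part of $\la$ of degree $0$ is a magnetic field, and the part of degree $1$ is a Gaussian thermostat. Let $E\to M$ be a complex vector bundle with a connection $\nabla$, not necessarily unitary, and let $\Phi$ be a smooth endomorphism of $E$. We pull these back to $SM$ without changing the notation. The operator $\nabla^{0,1}$ makes $E$ a holomorphic bundle, and the conjugate connection does the same for $\overline E$. Let $d(E,\nabla)$ be the largest degree of a holomorphic line subbundle of $E$ or of $\overline E$.

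\begin{theo}\label{thA}
Let $M$ be a closed oriented surface with $\chi(M)<0$. Assume that $\deg\la\leq1$ and that the flow of $F$ is Anosov. If $u\in C^\infty(SM,E)$ and $(\nabla_F+\Phi)u$ has degree at most $m$, then $u$ has finite degree. More precisely,
\[u_k=0\quad\text{whenever}\quad |k|\geq m\ \text{ and }\ |k|\,|\chi(M)|>d(E,\nabla).\]
\end{theo}

These flows are transitive \cite{Gh}, and $d=0$ for any connection on the trivial line bundle. The Livsic theorem therefore gives

\begin{corr}\label{corA}
For $F$ as in Theorem \ref{thA}, a smooth function of degree at most $m$ which integrates to zero over all closed orbits equals $Fu$ with $u$ smooth and $\deg u\leq\max(m-1,0)$.
\end{corr}

For Anosov magnetic flows this was known for $m\leq2$ by Ainsworth \cite{Ai}; see \cite{Be} for a recent account. For Gaussian thermostats it was known for $m\leq 1$ by Dairbekov--Paternain \cite{DP}, and under curvature assumptions by Assylbekov--Zhou \cite{AZ}. With a connection or a Higgs field, finiteness of the degree was known in negative curvature \cite{Pa,GPSU,PS}; to our knowledge it is new for Anosov surfaces even when $\la=0$. Theorem \ref{thA} also applies to $F+V(\la)$, which gives the attenuated tomography property left open for Anosov thermostats by Echevarr\'ia Cuesta \cite{EC}. Proposition \ref{sharp} shows that neither $\la$ nor the attenuation can be allowed to have degree $2$.

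Our second result removes hyperbolicity.

\begin{theo}\label{thB}
Let $M$ be a closed oriented surface with $\chi(M)<0$ and let $\la\in C^\infty(M)$ be real. Assume that the flow of $F=X+\la V$ has no conjugate points. Then\\
1) For $\ell\geq1$, every holomorphic differential of order $\ell$ is the lowest Fourier mode of an $F$-invariant distribution on $SM$.\\
2) If $u\in C^\infty(SM)$ and $\deg Fu\leq m$, then $\deg u\leq\max(m-1,0)$.
\end{theo}

Anosov metrics have no conjugate points \cite{Kl}, so this also contains Guillarmou's theorem. It is a statement about the cohomological equation: we do not prove a Livsic theorem outside the Anosov case. Neither hypothesis can simply be dropped, since flat tori, and surfaces containing an equatorial band of the round sphere, have smooth first integrals of infinite degree.

We now turn to arbitrary dimension. For $n\geq3$ the conjecture is known for $m\leq1$ \cite{DS}, in non-positive curvature by Croke--Sharafutdinov \cite{CS}, and for generic metrics by Ceki\'c--Lefeuvre \cite{CL}. Paternain--Salo--Uhlmann \cite{PSU2} proved it when the terminator value satisfies
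\begin{equation}\label{ter}
\beta_{\rm Ter}>\frac{m(m+n-1)}{2m+n-2}.
\end{equation}
Here $\beta_{\rm Ter}$ is the supremum of the $\beta$ for which $\ddot J+\beta R(J,\dot\gamma)\dot\gamma=0$ has no conjugate points. The condition \eqref{ter} holds for all $m$ only in non-positive curvature. We give a condition which does not depend on $m$ and allows positive curvature.

\begin{theo}\label{thC}
Let $(M,g)$ be closed, of dimension $n\geq2$. Assume that there is a real $\phi\in C^\infty(M)$ such that, for all orthonormal pairs $v,e$,
\begin{equation}\label{wsec}
\sec(v,e)+\nabla^2\phi(v,v)+d\phi(v)^2<0.
\end{equation}
Then the geodesic flow is Anosov, \eqref{deg} holds, and $\ker I_m\cap\ker D^*=0$ for all $m\geq0$.
\end{theo}

The left side of \eqref{wsec} is the weighted sectional curvature of Wylie \cite{Wy}. By \cite[Lemma 3.6]{Gu}, the operator $\Pi\,\pi_m^*$ of that paper is then injective on $\ker D^*$ as well. The theorem applies to the metrics of the type introduced by Gulliver \cite{Gul}, which are the standard examples of Anosov metrics with focal points.

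\begin{corr}\label{corC}
Let $p\in M$ and $b,\beta,R,R'>0$. Assume that $\sec\leq b^2$ on the ball $B(p,R)$, that $\sec\leq-\beta^2$ outside it, that the injectivity radius at $p$ is at least $R+R'$, and that
\[bR<\pi/2,\qquad b\tan(bR)<\beta\tanh(\beta R').\]
Then \eqref{wsec} holds for some $\phi$, and $\ker I_m\cap\ker D^*=0$ for all $m$.
\end{corr}

In every dimension, this class contains metrics for which \eqref{ter} fails for all $m\geq2$ (Remark \ref{examples}). We stress that \emph{the conjecture for arbitrary Anosov manifolds of dimension $n\geq3$ is not settled here}. Its analogue for simple manifolds with boundary was recently announced in \cite{Loc}; we do not use that work.

The three proofs are independent. For Theorem \ref{thA} we show that the transport twistor space of Bohr--Paternain \cite{BP1,BP2} is strongly pseudoconvex and that the zero section is its only compact curve, and then apply an $L^2$ vanishing theorem. The count of compact curves follows an idea of Mettler \cite{Me}, and the last step resembles Adachi's extension theorem for CR sections on disc bundles \cite{Ad}. For Theorem \ref{thB} we multiply fiberwise holomorphic invariant distributions, as in \cite{PSU1,Gu,BLP}. The new point is to start from spinors, for which the Pestov identity is coercive without hyperbolicity. Theorem \ref{thC} rests on an exact Pestov identity with weights in both the base point and the vertical frequency. Weights in the frequency alone were used by Paternain--Salo \cite{PS}.

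\section{Anosov flows on surfaces}

\subsection{Fourier modes and the Jacobi equation}
We use the formalism of Guillemin--Kazhdan \cite{GK}. Let $K$ be the Gaussian curvature and $H=[V,X]$. Then $[V,H]=-X$ and $[X,H]=KV$. The operators $\eta_\pm=\frac12(X\mp iH)$ map $\Omega_k:=C^\infty(SM)\cap\ker(V-ik)$ to $\Omega_{k\pm1}$. If $\mc K$ is the canonical bundle, $\Omega_k$ is the space of sections of $\mc K^k$, and $\eta_-$ is its $\db$ operator.

In this section $F$ is as in Theorem \ref{thA}, with flow $\varphi_t$. We have $F=F_{-1}+F_0+F_1$, where $F_{\pm1}=\eta_\pm+\la_{\pm1}V$ and $F_0=\la_0V$, and $[V,F_j]=ijF_j$. Set $G=[V,F]=H+V(\la)V$. Since $(F,G,V)$ is a frame, there are smooth real functions $p,q,\kappa$ with
\[[F,G]=pF+qG+\kappa V.\]
The Anosov property enters only through the next lemma.

\begin{lemm}\label{super}
There is $y\in C^\infty(SM)$ with $y>0$ and $F^2y-qFy+\kappa y<0$.
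\end{lemm}
\begin{proof}
Let $\xi$ be a covector annihilating $F$, let $\xi_t=(d\varphi_t^{-1})^T\xi$, and set $j(t)=\xi_t(V)$. Then $\dot j=-\xi_t(G)$ and $\ddot j-q\dot j+\kappa j=0$.

Let $E_u^*$ and $E_s^*$ be the annihilators of the weak unstable and weak stable bundles. The field $V$ is nowhere tangent to these two bundles \cite[Lemma 4.1]{DP}. Hence $|j(t)|$ is comparable to $|\xi_t|$ on $E_u^*$ and on $E_s^*$. On these lines $\dot j/j$ defines continuous functions $r_u,r_s$ on $SM$, which solve $Fr+r^2-qr+\kappa=0$. For some $C,c>0$ and all $t\geq0$,
\[\exp\int_0^tr_s\circ\varphi_\sigma\,d\sigma\leq Ce^{-ct},\qquad \exp\Big(-\int_0^tr_u\circ\varphi_\sigma\,d\sigma\Big)\leq Ce^{-ct}.\]
The function $b=r_u-r_s$ never vanishes, because $(j,\dot j)$ determines $\xi$. These bounds then force $b>0$. Define the positive continuous functions
\[y_s=\int_{-\infty}^0\frac{\exp(\int_t^0r_s\circ\varphi_\sigma\,d\sigma)}{b\circ\varphi_t}\,dt,\qquad y_u=\int_0^\infty\frac{\exp(-\int_0^tr_u\circ\varphi_\sigma\,d\sigma)}{b\circ\varphi_t}\,dt.\]
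They satisfy $Fy_s=r_sy_s+1/b$ and $Fy_u=r_uy_u-1/b$. Thus $y=y_s+y_u$ satisfies $Fy=r_sy_s+r_uy_u$ and $F^2y-qFy+\kappa y=-1$.

To make $y$ smooth, let $\theta_\epsilon$ be a mollifier on $\rr$ and $y^\epsilon=\int\theta_\epsilon(t)\,y\circ\varphi_t\,dt$. For small $\epsilon$, the function $y^\epsilon$ satisfies both strict inequalities. Fix such an $\epsilon$, and replace $y$ in this integral by a smooth function uniformly close to it. This changes $y^\epsilon$, $Fy^\epsilon$ and $F^2y^\epsilon$ arbitrarily little.
\end{proof}

\subsection{The twistor space}
We recall the construction of \cite{BP1,BP2}. Let $Z\subset TM$ be the open unit disc bundle and $Q$ its zero section. Identify $Z\setminus Q$ with $SM\times(0,\infty)$ by $(x,v,\tau)\mapsto(x,e^{-\tau}v)$, and set
\[\bar L_1=\tau(V+i\pl_\tau),\qquad \bar L_2=\sum_{|j|\leq1}e^{-j\tau}F_j.\]
Take isothermal coordinates, $g=e^{2\alpha}|dz|^2$, with fiber angle $\theta$, and let $\mu=e^{-\tau+i\theta}$. Then $\eta_+=e^{-\alpha+i\theta}(\pl_z+i\alpha_z\pl_\theta)$, and $\eta_-$ is its conjugate. Hence $V+i\pl_\tau=-2i\bar\mu\pl_{\bar\mu}$, and modulo $\pl_{\bar\mu}$,
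\[\mu\bar L_2\equiv\Xi:=e^{-\alpha}(\pl_{\bar z}+\mu^2\pl_z)+c(z,\mu)\,\mu\pl_\mu,\]
where $c$ is a quadratic polynomial in $\mu$ with smooth coefficients. The fields $\pl_{\bar\mu}$ and $\Xi$ commute, and together with their conjugates they form a frame for $|\mu|<1$. They therefore span $T^{0,1}Z$ for a complex structure on $Z$. The fibers of $Z\to M$ are complex curves. So is $Q$, and $Q\cdot Q=\chi(M)$.

\textbf{The end of $Z$.} Let $\mc V$ be the span of $F,\tau G,\tau V,\tau\pl_\tau$ over the complex functions on $SM\times[0,\tau_0]$ that are smooth up to $\tau=0$. It is closed under brackets, and $[\mc V,\tau\mc V]\subset\tau\mc V$. Since $\bar L_2\equiv F+i\tau G$ modulo $\tau\mc V$, the fields $L_1,L_2,\bar L_1,\bar L_2$ are a basis of $\mc V$ for small $\tau_0$.

\begin{lemm}\label{levi}
Let $y$ be as in Lemma \ref{super} and $\rho=-\log(\tau y)$. For small $\tau$, the matrix $\pl\db\rho(L_a,\bar L_b)$ is bounded and uniformly positive definite.
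\end{lemm}
\begin{proof}
Modulo $\tau\mc V$ we have
\[\begin{gathered}
{}[L_1,\bar L_1]\equiv-2i\tau V=-i(L_1+\bar L_1),\qquad [L_1,\bar L_2]\equiv2\tau G\equiv-i(\bar L_2-L_2),\\
[L_2,\bar L_2]\equiv2i\tau[F,G]\equiv q(\bar L_2-L_2)+i\kappa(L_1+\bar L_1).
\end{gathered}\]
With $r=Fy/y$, we have $\bar L_1\rho=-i$ and $\bar L_2\rho=-r$, up to $\tau$ times functions smooth up to $\tau=0$. The formula $\pl\db\rho(L_a,\bar L_b)=L_a\bar L_b\rho-[L_a,\bar L_b]^{0,1}\rho$ shows that the matrix is
\[\begin{pmatrix}1&-ir\\ ir&-Fr+qr-\kappa\end{pmatrix}+\mc O(\tau).\]
The determinant of the first term is $-(F^2y-qFy+\kappa y)/y>0$.
\end{proof}

Let $\mc L=\mc O(Q)$, and let $s$ be its canonical section, which vanishes simply along $Q$.

\begin{prop}\label{metric}
There is a Hermitian metric on $\mc L$ such that $\omega:=-i\Theta(\mc L)$ is a complete K\"ahler form on $Z$, and $\log|s|^2=c\rho+c'$ outside a compact set, with constants $c>0$ and $c'$.
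\end{prop}
\begin{proof}
Extend $\rho$ from the region of small $\tau$ to a smooth exhaustion of $Z$. By Lemma \ref{levi} it is strictly plurisubharmonic outside a compact set. By Grauert's theorem \cite{Gr1,Gr2}, such a surface is a modification of a Stein space at finitely many points. In particular, global holomorphic functions give local coordinates at every point which does not lie on a compact curve.

The only compact irreducible curve is $Q$. Indeed, let $C$ be another one. Its homology class is $N[Q]$, where $N$ is the intersection number of $C$ with any fiber. Since $C$ meets some fiber and is not contained in it, $N>0$. But then $0\leq C\cdot Q=N\chi(M)<0$.

As $\deg\mc L|_Q<0$, we can choose a metric on $\mc L$ whose curvature is negative on $TQ$ and with $|s|=1$ outside a compact set. Along $Q$, the form $i\pl\db|s|^2$ is semipositive with kernel $TQ$. Multiply the metric by $\exp(C_1\vartheta|s|^2)$, where $\vartheta\in C_c^\infty(Z)$ equals $1$ near $Q$ and $C_1$ is large. Then $-i\Theta(\mc L)>0$ on the closure of a relatively compact neighborhood $U$ of $Q$.

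Choose $t_1<t_2$ so that $U\subset\{\rho<t_1\}$ and $\rho$ is strictly plurisubharmonic on $\{\rho\geq t_1\}$. By the first two paragraphs, some finite sum $h=\sum|h_j|^2$ with $h_j\in\mc O(Z)$ is strictly plurisubharmonic on $\{\rho\leq t_2\}\setminus U$. Choose $c_1>0$ and $c_2$ so that $c_1\rho-c_2$ is less than $h$ on $\{\rho=t_1\}$ and greater than $h$ on $\{\rho=t_2\}$. Let $\Psi$ equal $h$ on $\{\rho\leq t_1\}$, equal $c_1\rho-c_2$ on $\{\rho\geq t_2\}$, and be a regularized maximum of the two in between. It is smooth and plurisubharmonic, and strictly so outside $U$.

Multiplying the metric by $e^{C_2\Psi}$ with $C_2$ large makes $\omega$ positive everywhere. Outside a compact set $\omega=c\,i\pl\db\rho$. By Lemma \ref{levi} the exhaustion $\rho$ has bounded gradient, so $\omega$ is complete.
\end{proof}

Near $\tau=0$, the metric $\omega$ is comparable to the one in which $F,\tau G,\tau V,\tau\pl_\tau$ are orthonormal. Its volume form is thus comparable to $\tau^{-3}d\tau$ times the Liouville measure.

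\subsection{Proof of Theorem \ref{thA}}
Let $\mc E$ be the pull-back of $E$ to $Z$. Define
\[\db\sigma(\bar L_1)=\nabla_{\bar L_1}\sigma,\qquad \db\sigma(\bar L_2)=P_\tau\sigma,\qquad P_\tau:=\nabla_{\bar L_2}+\Phi.\]
In a local frame of $E$ this reads $\db\sigma(\pl_{\bar\mu})=\pl_{\bar\mu}\sigma$ and $\db\sigma(\Xi)=\Xi\sigma+A(z,\mu)\sigma$, where $A$ is a quadratic polynomial in $\mu$. So the operator extends across $Q$ and is integrable, and $\mc E$ is a holomorphic bundle.

Give $\mc E$ a Hermitian metric pulled back from $M$. In a unitary frame of $E$, the Chern connection form of $\mc E$, evaluated on elements of $\mc V$, is smooth up to $\tau=0$. As $\mc V$ is closed under brackets, $\Theta(\mc E)$ is bounded with respect to $\omega$.

We use the Andreotti--Vesentini--H\"ormander theorem \cite[Ch.~VIII, \S4]{De}. It says that, on a complete K\"ahler manifold, if $[i\Theta,\Lambda_\omega]\geq1$ on $(0,1)$-forms with values in a Hermitian holomorphic bundle, then every $\db$-closed $L^2$ form of this type is $\db$ of an $L^2$ section. In dimension two, $[\omega,\Lambda_\omega]=-1$ on $(0,1)$-forms. Hence
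\[[i\Theta(\mc E\otimes\mc L^N),\Lambda_\omega]=N+\mc O(1).\]
We fix $N\geq m$ so large that the theorem applies to $\mc E\otimes\mc L^N$.

Let $f=(\nabla_F+\Phi)u$ and $f^\tau=\sum_{|k|\leq m}e^{-k\tau}f_k$. Define a $(0,1)$-form $\gamma$ on $Z\setminus Q$ by $\gamma(\bar L_1)=0$ and $\gamma(\bar L_2)=f^\tau$. Then $\gamma(\Xi)=\mu f^\tau$ is a Laurent polynomial in $\mu$ with a pole of order at most $m$. Therefore $\gamma$ is $\db$-closed and $s^N\gamma$ is smooth on $Z$.

By Borel's lemma there is a smooth section $\tilde u$ over $SM\times[0,\infty)$, vanishing for $\tau\geq1$, with Taylor series $\sum_j(i\tau V)^ju/j!$ at $\tau=0$. Then $(V+i\pl_\tau)\tilde u=\mc O(\tau^\infty)$. The operator $V+i\pl_\tau$ commutes with $P_\tau$ and annihilates $f^\tau$, and $P_\tau\tilde u-f^\tau$ vanishes at $\tau=0$. By induction on its Taylor coefficients, $P_\tau\tilde u-f^\tau=\mc O(\tau^\infty)$.

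It follows that $s^N(\db\tilde u-\gamma)$ is a smooth closed form on $Z$. It is in $L^2$, because $|s|$ and the volume form grow only like powers of $1/\tau$. So it equals $\db\sigma$ for some $L^2$ section $\sigma$ of $\mc E\otimes\mc L^N$, which is smooth by ellipticity.

The section $\tilde u-s^{-N}\sigma$ of $\mc E$ satisfies $\db(\tilde u-s^{-N}\sigma)=\gamma$. It is thus holomorphic on each punctured fiber, with a pole of order at most $N$ at the origin. Its Fourier modes of index $k<-N$ vanish. For such $k$, since $|s|\geq1$ near $\tau=0$,
\[\int_0^{\tau_0}\|\tilde u_k(\tau)\|^2_{L^2(SM)}\frac{d\tau}{\tau^3}=\int_0^{\tau_0}\|(s^{-N}\sigma)_k(\tau)\|^2_{L^2(SM)}\frac{d\tau}{\tau^3}\leq C\|\sigma\|^2_{L^2}<\infty.\]
Therefore $u_k=\tilde u_k(0)=0$ for all $k<-N$.

Suppose that the lowest non-zero mode $u_k$ has $k\leq-m$. The mode $k-1$ of the equation reads $\nabla_{\eta_-}u_k+ik\la_{-1}u_k=0$. This says that $u_k$ is a holomorphic section of $E\otimes\mc K^k$, for a holomorphic structure on $\mc K^k$ modified by $\la_{-1}$. So $E$ receives a non-zero holomorphic map from a line bundle of degree $|k||\chi(M)|$. The image generates a line subbundle of at least that degree, whence $|k||\chi(M)|\leq d(E,\nabla)$. This proves the theorem for $k\leq0$. For $k\geq0$, apply the same argument to the section $\bar u$ of $\overline E$. \qed

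\subsection{Optimality}

\begin{prop}\label{sharp}
Let $(M,g)$ be a closed oriented surface with Anosov geodesic flow.\\
1) There are $A$ of degree at most $2$ and a smooth $u$ of infinite degree with $(X+A)u=0$.\\
2) There are real functions $\la$ of degree at most $2$, arbitrarily small in $C^\infty$, and smooth functions $u$ of infinite degree with $\deg(X+\la V)u\leq2$.
\end{prop}
\begin{proof}
Let $a\in\Omega_{-1}$ be non-zero with $|a|<1$. For 1), take $u=e^a$ and $A=-Xa$. For 2), take $u=\log(1-a)$ and $\la=\la_{-2}+\la_2$, where $\la_2=\overline{\la_{-2}}$ and $\la_{-2}\in\Omega_{-2}$ is the unique solution of
\[\la_{-2}+a^4\,\overline{\la_{-2}}=-i(\eta_-a+a^2\eta_+a).\]
It tends to $0$ with $a$. This equation gives
\[(X+\la V)a=(1-a^3)\eta_+a+(1-a)\eta_-a-i(1-a^4)a\la_2.\]
Dividing by $1-a$, we see that $(X+\la V)u$ has only modes between $-2$ and $1$.
\end{proof}

In 2) the flow is Anosov and transitive by structural stability, so $u$ is unique up to a constant. Thus Corollary \ref{corA} also fails for $\deg\la=2$.

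\section{Surfaces without conjugate points}

In this section $\la\in C^\infty(M)$, so $F$ preserves the Liouville measure. With $\KK=K-H\la+\la^2$ we have
\begin{equation}\label{brackets}
[V,F]=H,\qquad [V,H]=-F+\la V,\qquad [F,H]=-\la F+\KK V.
\end{equation}
The absence of conjugate points means that no non-zero solution of $\ddot j+\KK j=0$ along an orbit vanishes twice.

\subsection{Invariant spinors}
Fix a square root $\mc K^{1/2}$ of $\mc K$. It defines a double cover of $SM$, to which $X,H,V$ lift. Let $\zeta$ be a flat unitary line bundle on $M$. The sections of $\zeta$ over the double cover which are odd under the deck transformation decompose into modes $\Omega_k(\zeta)$, $k\in\frac12+\zz$. Here $\Omega_k(\zeta)$ is the space of sections of $\mc K^k\otimes\zeta$, and $\eta_-$ is again $\db$.

As $\zeta$ is flat, \eqref{brackets} holds on these sections. Using $V\KK=F\la$, it gives $[FV,VF]=-F^2+V\KK V$. Hence we have the Pestov identity
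\begin{equation}\label{pestov}
\|VF\psi\|^2-\|F\psi\|^2=\mc Q(V\psi),\qquad \mc Q(\psi):=\|F\psi\|^2-\cjg\KK\psi,\psi\cjd,
\end{equation}
both for these sections and for functions on $SM$.

We have $\mc Q\geq0$. Indeed, along each orbit $\int(|\dot j|^2-\KK|j|^2)dt\geq0$ for compactly supported $j$. Apply this to $j(t)=\vartheta(t/T)\,\psi\circ\varphi_t$ with $\vartheta\in C_c^\infty(\rr)$, integrate over the initial point, divide by $T$ and let $T\to\infty$.

\begin{lemm}\label{spinor}
Let $a\in\Omega_{1/2}(\zeta)$ with $\eta_-a=0$. There are $w_k\in\Omega_k(\zeta)$, with $w_k=0$ for $k<0$ and $w_{1/2}=a$, such that
\begin{equation}\label{rec}
\eta_-w_{k+1}+ik\la w_k+\eta_+w_{k-1}=0\quad\text{for all }k,
\end{equation}
and $\|w_k\|_{L^p}\leq C_p|k|^3$ for every $p<\infty$.
\end{lemm}
\begin{proof}
Let $\psi$ be a finite sum of modes of index at least $1/2$. By \eqref{pestov}, $\sum_k(k^2-1)\|(F\psi)_k\|^2\geq0$. Only the indices $k\geq-1/2$ occur in this sum, so
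\[\tfrac34\|(F\psi)_{1/2}\|^2\leq\sum_{k\geq3/2}k^2\|(F\psi)_k\|^2.\]
Thus the linear form $((F\psi)_k)_{k\geq3/2}\mapsto-\cjg(F\psi)_{1/2},a\cjd$ is well defined and bounded for the norm on the right. By the Riesz theorem there are $L^2$ modes $w_k$, $k\geq3/2$, with $\sum k^{-2}\|w_k\|^2<\infty$ and $\sum_{k\geq1/2}\cjg(F\psi)_k,w_k\cjd=0$ for all such $\psi$. This is \eqref{rec} for $k\geq1/2$. For $k=-1/2$, \eqref{rec} is the equation $\eta_-a=0$. Since $\eta_-$ is elliptic on each mode, the $w_k$ are smooth by induction.

From $[\eta_+,\eta_-]=\frac i2KV$ we get
\[\|\eta_+w_k\|^2=\|\eta_-w_k\|^2-\tfrac k2\cjg Kw_k,w_k\cjd.\]
As $\|w_k\|\leq Ck$, \eqref{rec} gives $\|\eta_-w_{k+1}\|\leq\|\eta_-w_{k-1}\|+Ck^2$, and so $\|\eta_\pm w_k\|\leq Ck^3$. By Kato's inequality, the function $|w_k|$ on $M$ has $H^1$ norm at most $Ck^3$. We conclude with the embedding $H^1(M)\subset L^p(M)$.
\end{proof}

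\subsection{Proof of Theorem \ref{thB}}
\textbf{Invariant distributions.} Let $q\in\Omega_\ell$ be non-zero with $\eta_-q=0$. Its divisor has degree $\ell|\chi(M)|$. Split it into $2\ell$ effective divisors $D_j$, each of degree $|\chi(M)|/2=\deg\mc K^{1/2}$.

A holomorphic line bundle of degree zero has a unique compatible flat unitary connection. So $\mc O(D_j)=\mc K^{1/2}\otimes\zeta_j$ with $\zeta_j$ flat and unitary, and $\bigotimes_j\zeta_j$ is trivial as a flat bundle. Hence $q=a_1\cdots a_{2\ell}$ with $a_j\in\Omega_{1/2}(\zeta_j)\cap\ker\eta_-$. Let $w^{(j)}_k$ be given by Lemma \ref{spinor} for $a_j$, and set
\[W_k=\sum_{k_1+\dots+k_{2\ell}=k}w^{(1)}_{k_1}\cdots w^{(2\ell)}_{k_{2\ell}}\in\Omega_k.\]
Each sum is finite, $W_k=0$ for $k<\ell$, and $W_\ell=q$. By H\"older's inequality, $\|W_k\|_{L^2}$ grows polynomially, so $W=\sum W_k$ is a distribution on $SM$. By the Leibniz rule the $W_k$ satisfy \eqref{rec}, that is, $FW=0$. This proves 1).

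\textbf{Reduction to first integrals.} We may take $u$ real. Let $f=Fu$ have degree at most $m$, with $m\geq1$. For $q\in\Omega_m\cap\ker\eta_-$ and $W$ as above,
\[\cjg f_m,q\cjd=\cjg Fu,W\cjd=0.\]
Since $\eta_+:\Omega_{m-1}\to\Omega_m$ is elliptic with adjoint $-\eta_-$, we get $f_m=\eta_+h$ with $h\in\Omega_{m-1}$. If $m\geq2$, then $F(u-h-\bar h)$ has degree at most $m-1$. By induction we are reduced to $m\leq1$.

If $m=1$, write $h=h'+ih''$ with $h',h''\in C^\infty(M)$ real, and replace $u$ by $u-h'$. Then $Fu=f_0+Hh''$. If $m=0$, this holds with $h''=0$. Now \eqref{pestov} reads $-\|f_0\|^2=\mc Q(Vu)$. So $f_0=0$ and $\mc Q(Vu)=0$, and since $\mc Q\geq0$ this implies $(F^2+\KK)Vu=0$. On the other hand, \eqref{brackets} gives
\[FVu=-Xh''-Hu,\qquad (F^2+\KK)Vu=-(X^2+H^2)h''.\]
Pairing the last equation with $h''$ shows that $Hh''=0$. Hence $Fu=0$.

\textbf{First integrals are constant.} The function $j=Vu$ solves the Jacobi equation along each orbit, and $Fj=-Hu$. Suppose that $Vu=0$ and $du\neq0$ at some point. Then $Fj\neq0$ there, so $\{j=0\}$ contains a small surface on which $Fj\neq0$. This surface is transverse to $F$, and by Poincar\'e recurrence some orbit meets it twice. This contradicts the absence of conjugate points.

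Thus $Vu\neq0$ wherever $du\neq0$. If $u$ were not constant, it would have a non-empty regular level set. This is a closed surface transverse to the fibers, hence a finite cover of $M$. It also carries the non-vanishing tangent field $F$, which contradicts $\chi(M)<0$. \qed

\section{A weighted Pestov identity in any dimension}

Let now $n\geq2$. Let $\nabla_v$ be the gradient along the fibers of $SM$, and $\Lambda\geq0$ the Laplacian of the fibers. We write $w=\sum_{k\geq0}w_k$ for the decomposition into spherical harmonics, so that $\Lambda w_k=\Lambda_kw_k$ with $\Lambda_k=k(k+n-2)$. Indices refer to an orthonormal frame, and repeated indices are summed. The horizontal derivatives $\nabla_i$ commute with $\Lambda$, and $X=v_i\nabla_i$.

\subsection{Computations in one fiber}
Fix an integer $\nu\geq2$. We extend functions on $S^{n-1}$ to $\rr^n\setminus\{0\}$, positively homogeneously of degree $\nu$. Let $\pl_i$ be the Euclidean derivatives and $\Delta=\pl_i\pl_i$. The rotation fields $L_{ij}=v_i\pl_j-v_j\pl_i$ are skew-adjoint and commute with $\Lambda$.

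For a real symmetric matrix $h$, we also write $h$ for the function $h(v,v)$. With $c=\nu/2-1$, set
\[S(h)=\nu\tr h+2c\,h_{jl}v_j\pl_l-h(v,v)\Delta.\]
For $a\in\rr^n$, let $b=a_iv_i$ and $\pl_a=a_i\pl_i$, and set
\[\Gamma_i=b\,\pl_i-\tfrac\nu2a_i,\qquad S_j=\nu a_j+c(b\,\pl_j+v_j\pl_a)-b\,v_j\Delta.\]
Thus $S_j=S(h)$ when $h$ is the symmetrization of $e_j\otimes a$. All these operators preserve homogeneity and parity.

Define weights $\omega_k$, for $k\equiv\nu$ modulo $2$, by $\omega_k=0$ for $k\leq\nu$, $\omega_{\nu+2}=1$, and
\begin{equation}\label{omega}
(k-\nu)(k+n)\,\omega_{k+2}=k(k+n+\nu)\,\omega_k.
\end{equation}
This relation holds for all $k\geq0$ of that parity. The weights are non-decreasing and grow polynomially. Let $\omega$ be the operator $w\mapsto\sum\omega_kw_k$ on functions with the parity of $\nu$.

\begin{lemm}\label{algebra}
1) We have $L_{ij}\Gamma_i=S_j$ and $S_j\Gamma_j=-S(a\otimes a)$.\\
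2) For $w$ a spherical harmonic of degree $k$, $S(h)w$ has only components of degrees $k$ and $k\pm2$. They are
\[\begin{gathered}
(S(h)w)_{k+2}=(k-\nu)(k+n)(hw)_{k+2},\\
(S(h)w)_{k-2}=(k-2)(k-2+n+\nu)(hw)_{k-2},\\
(S(h)w)_k=\Lambda_k(hw)_k-\tfrac{\nu+2}2\big((nh-\tr h)w\big)_k.
\end{gathered}\]
In particular $\omega S(h)$ is symmetric.
\end{lemm}
\begin{proof}
By Euler's relation,
\[L_{ij}\,b\,\pl_i=\nu a_j+(\nu-1)b\,\pl_j-v_j\pl_a-b\,v_j\Delta,\qquad L_{ij}a_i=b\,\pl_j-v_j\pl_a.\]
This gives the first identity. Similarly,
\[\begin{split}
S_j\,b\,\pl_j&=\nu b\,\pl_a+c(b\,\pl_a+b^2\Delta)+c\big(\nu|a|^2+(\nu-1)b\,\pl_a\big)\\
&\qquad-2(\nu-1)b\,\pl_a-(\nu-2)b^2\Delta\\
&=c\big(\nu|a|^2+2c\,b\,\pl_a-b^2\Delta\big)=c\,S(a\otimes a).
\end{split}\]
Since $a_jS_j=S(a\otimes a)$ and $c-\nu/2=-1$, the second identity follows.

On the sphere, $\Delta=\nu(\nu+n-2)-\Lambda$ and $h_{jl}v_j\pl_l=\nu h+Y$, where $Y=\frac12\nabla_vh\cdot\nabla_v$. Therefore
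\[S(h)=\nu\tr h+(\nu-2)Y+h(\Lambda-n\nu).\]
Moreover $4Y=(\Lambda h)-[\Lambda,h]$ and $\Lambda h=2(nh-\tr h)$. Inserting $\Lambda_{k+2}-\Lambda_k=4k+2n$ gives the three formulas. The symmetry of $\omega S(h)$ is then exactly \eqref{omega}.
\end{proof}

For $n$-tuples $T,T'$ of smooth functions with the parity of $\nu$, define the Hermitian form
\[B(T,T')=\cjg\omega L_{ij}T_i,T'_j\cjd.\]

\begin{lemm}\label{sign}
If $v_iT_i$ has degree at most $\nu+1$, then $B(T,T)\leq0$.
\end{lemm}
\begin{proof}
Write multiplication by $v_i$ as $v_i^++v_i^-$, where $v_i^\pm$ changes the degree of a spherical harmonic by $\pm1$. Then $(v_i^+)^*=v_i^-$. For a harmonic polynomial $P$ of degree $k\geq2$, we have $v_i^-P=(2k+n-2)^{-1}\pl P/\pl v_i$ and $v_i^+P=v_iP-|v|^2v_i^-P$. Substituting these formulas gives, in degree $k$,
\[L_{ij}=(2k+n)v_j^-v_i^+-(2k+n-4)v_j^+v_i^--\delta_{ij}.\]
With $A_k^\pm=v_i^\pm(T_i)_k$, it follows that
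\[B(T,T)\leq\sum_{k\geq\nu+2}\omega_k\big((2k+n)\|A_k^+\|^2-(2k+n-4)\|A_k^-\|^2\big).\]
By assumption $A_k^+=-A_{k+2}^-$ for $k\geq\nu+2$. So the right side is at most $\sum_{k\geq\nu+2}(2k+n)(\omega_k-\omega_{k+2})\|A_k^+\|^2\leq0$.
\end{proof}

\subsection{The identity}
We now apply these constructions in each fiber of $SM$, with $a=d\phi$, and use the $L^2(SM)$ inner product. Let
\[h=\nabla^2\phi+d\phi\otimes d\phi,\qquad \mc R(w,w')=\int_{SM}\cjg R(\nabla_vw,v)v,\nabla_vw'\cjd.\]
The commutator $[\nabla_i,\nabla_j]$ is the vertical field $-R(e_i,e_j)v$. Integration by parts thus gives the classical Pestov identity in the form
\begin{equation}\label{classical}
\cjg L_{ij}\nabla_iw,\nabla_jw'\cjd=\tfrac12\cjg L_{ij}[\nabla_i,\nabla_j]w,w'\cjd=-\mc R(w,w').
\end{equation}
In particular $\mc R(w_k,w_l)=0$ for $k\neq l$.

\begin{prop}\label{identity}
Let $w\in C^\infty(SM)$ have the parity of $\nu$, and let $T_i=\nabla_iw+\Gamma_iw$. Then
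\[B(T,T)=-\sum_k\omega_k\mc R(w_k,w_k)-\cjg\omega S(h)w,w\cjd.\]
\end{prop}
\begin{proof}
By \eqref{classical}, $B(\nabla w,\nabla w)=-\sum\omega_k\mc R(w_k,w_k)$. By Lemma \ref{algebra}, $B(\Gamma w,\nabla w)=\cjg\omega S_jw,\nabla_jw\cjd$, and $\omega S_j$ is symmetric in each fiber. The divergence theorem, applied to the vector field $\cjg\omega S_jw,w\cjd_{L^2(S_xM)}e_j$ on $M$, gives
\[2\re B(\Gamma w,\nabla w)=-\cjg\omega S(\nabla^2\phi)w,w\cjd.\]
Finally, by Lemma \ref{algebra} again,
\[B(\Gamma w,\Gamma w)=\cjg\omega S_jw,\Gamma_jw\cjd=\cjg w,\omega S_j\Gamma_jw\cjd=-\cjg\omega S(d\phi\otimes d\phi)w,w\cjd.\qedhere\]
\end{proof}

\begin{prop}\label{high}
Assume \eqref{wsec}. There is $\nu_0$ such that, for $\nu\geq\nu_0$, every $u\in C^\infty(SM)$ with the parity of $\nu$ and with $\deg Xu\leq\nu+1$ has degree at most $\nu$.
\end{prop}
\begin{proof}
Let $w=e^{-\nu\phi/2}u$. Then $v_iT_i=Xw+\frac\nu2bw=e^{-\nu\phi/2}Xu$. By Lemma \ref{sign} and Proposition \ref{identity},
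\begin{equation}\label{lower}
0\leq J:=\sum_k\omega_k\mc R(w_k,w_k)+\cjg\omega S(h)w,w\cjd.
\end{equation}
Set $z_k=\sqrt{\omega_k}\,w_k$. Below, sums run over $k\geq\nu+2$ with the parity of $\nu$, and $C$ does not depend on $\nu$. For a sequence $t=(t_k)$ in $[-1,1]$, let
\[J(t)=\sum_k\Big(\mc R(z_k,z_k)+\Lambda_k\cjg hz_k,z_k\cjd+t_k(\Lambda_k+\Lambda_{k+2})\re\cjg hz_k,z_{k+2}\cjd\Big).\]
By Lemma \ref{algebra} and \eqref{omega}, $J\leq J(t^0)+C\nu\sum\|z_k\|^2$, where
\[t^0_k=\frac{2\sqrt{(k-\nu)(k+n)\,k(k+n+\nu)}}{\Lambda_k+\Lambda_{k+2}}.\]
We have $t_k^0\in[0,1]$, because $(k-\nu)(k+n+\nu)\leq k(k+n)$ and $\Lambda_k+\Lambda_{k+2}=2(k^2+nk+n)$.

Let $\delta>0$ be such that the left side of \eqref{wsec} is at most $-\delta$. Suppose first that all $t_k$ equal $\pm1$. Choose signs $\epsilon_k$ with $\epsilon_k\epsilon_{k+2}=t_k$, and let $z=\sum\epsilon_kz_k$. Since
\[\re\cjg h\Lambda z,z\cjd=\int_{SM}h|\nabla_vz|^2+\tfrac12\cjg(\Lambda h)z,z\cjd,\]
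and $\mc R$ is diagonal in the modes, \eqref{wsec} yields
\[J(t)=\mc R(z,z)+\re\cjg h\Lambda z,z\cjd\leq\sum_k(-\delta\Lambda_k+C)\|z_k\|^2.\]
The function $J(t)$ is affine in $t$. Averaging over independent random signs $t_k$ with means $t_k^0$, we obtain the same bound for $J(t^0)$. With \eqref{lower}, this gives
\[0\leq\sum_k(-\delta\Lambda_k+C\nu)\,\omega_k\|w_k\|^2.\]
As $\Lambda_k\geq\nu^2$ in this sum, for large $\nu$ we get $w_k=0$ for all $k\geq\nu+2$.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}
Let $u$ be smooth with $\deg Xu\leq m$. Since $X$ exchanges even and odd functions, we may assume that $u$ is even or odd. By Proposition \ref{high}, $u$ has finite degree $k$. Suppose that $k\geq\max(m,1)$. Then $\deg Xu\leq k-1$ by parity.

The function $u$ is the restriction of a homogeneous polynomial of degree $k$ which, at some point of $M$, is not divisible by $|v|^2$. As $|v|^2$ has no repeated factor, the same holds for the powers of this polynomial. So $u^j$ has degree exactly $jk$, while $X(u^j)=ju^{j-1}Xu$ has degree at most $jk-1$. For large $j$, this contradicts Proposition \ref{high} with $\nu=jk-2$. We have proved \eqref{deg}.

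Next we check that the flow is Anosov. Along a unit speed geodesic, $y=e^\phi$ satisfies $\ddot y=h(\dot\gamma,\dot\gamma)y$. If $r$ is the norm of a non-zero normal Jacobi field, then \eqref{wsec} gives $\ddot r\geq(h(\dot\gamma,\dot\gamma)+\delta)r$ where $r\neq0$. Hence
\[\frac d{dt}\Big(y^2\frac d{dt}\frac ry\Big)\geq\delta yr.\]
So $r/y$ is a strictly convex function of the parameter $\int y^{-2}dt$; the zeros of $r$ only add convex corners. Therefore $r$ vanishes at most once and is unbounded. By Eberlein's criterion \cite{Eb}, a closed manifold with no conjugate points and no non-zero bounded normal Jacobi field has Anosov geodesic flow.

Finally, let $I_mf=0$ and $D^*f=0$. By \cite{DMM}, $\pi_m^*f=Xu$ with $u$ smooth, and we may take $u$ with the parity of $m-1$. If $m=0$, \eqref{deg} gives $u=0$ and so $f=0$. If $m\geq1$, it gives $u=\pi_{m-1}^*f'$ for a smooth tensor $f'$. Then $f=Df'$, and $\|f\|^2=\cjg D^*f,f'\cjd=0$. \qed

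\subsection{Gulliver's metrics}

\begin{proof}[Proof of Corollary \ref{corC}]
Choose $b_1>b$ with $b_1R<\pi/2$ and $b_1\tan(b_1R)<\beta\tanh(\beta R')$. Let $r$ be the distance to $p$. We take $\phi=\phi(r)$, with $\phi=\log\cos(b_1r)$ for $r\leq R$. The solution of $\psi'+\psi^2=\beta^2$ with $\psi(R)=-b_1\tan(b_1R)$ reaches $0$ before $R+R'$. We can therefore extend $\phi$ smoothly so that $\phi'\leq0$ and $\phi''+\phi'^2<\beta^2$ for $r\geq R$, with $\phi$ constant near $R+R'$ and beyond. Then
\[h=(\phi''+\phi'^2)\,dr^2+\phi'\,\nabla^2r.\]
For $r\leq R$, Hessian comparison gives $\nabla^2r\geq b\cot(br)\geq b_1\cot(b_1r)$ on $\ker dr$. Hence $h\leq-b_1^2g$, and \eqref{wsec} holds there. For $R\leq r<R+R'$ the curvature is negative, so $\nabla^2r$ remains non-negative and $h<\beta^2g$. Elsewhere $h=0$. Thus \eqref{wsec} holds everywhere.
\end{proof}

\begin{rem}\label{examples}
We recall the examples of \cite{Gul}. Fix $0<R_0<R<\pi/2$ and $\beta>\tan R$. Choose an increasing smooth function $\varsigma$ with $\varsigma''\geq-\varsigma$, equal to $\sin r$ for $r\leq R_0$ and to $\beta^{-1}\sinh(\beta(r-r_0))$ for $r\geq R$, for a suitable $r_0$. The metric $dr^2+\varsigma(r)^2g_{S^{n-1}}$ has $\sec\leq1$, because $\varsigma^2+\varsigma'^2$ is non-decreasing. For $r\geq R$ it has curvature $-\beta^2$.

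Graft this metric into a closed manifold of curvature $-\beta^2$ with large injectivity radius. Corollary \ref{corC} applies to the result, which contains a round ball of curvature $1$ and radius $R_0$. Along a diameter of that ball, one sees that there are focal points if $R_0>\pi/4$, and that $\beta_{\rm Ter}\leq(\pi/(2R_0))^2$. For $R_0$ close to $\pi/2$ this is less than $3/2$, so \eqref{ter} fails for every $m\geq2$.
\end{rem}

\end{document}
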